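# Self-avoiding walk on nonamenable transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every nonamenable vertex-transitive graph the critical two-point function of self-avoiding walk is a bounded operator on $\ell^2$. Consequently the walk is ballistic, there are exponentially fewer polygons than walks, and the bubble condition holds. The bounds depend only on the degree and the spectral radius, which gives locality of the connective constant for uniformly nonamenable graphs. We also prove that the number of $n$-step walks is $A\mu^n(1+O(e^{-\varepsilon n}))$ and that the infinite self-avoiding walk exists.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, simple, vertex-transitive graph of finite degree $d$, with root $o$. Let $P$ be the transition operator of simple random walk on $\ell^2(V)$. The graph is *nonamenable* if $\|P\|<1$.

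Let $c_n$ be the number of $n$-step self-avoiding walks (SAWs) from $o$, let $\mathbb P_n$ be the uniform measure on them, and let $c_n(x,y)$ count $n$-step SAWs from $x$ to $y$. The connective constant is $\mu=\lim c_n^{1/n}$, and $c_n\ge\mu^n$ by submultiplicativity. Let $\mu_p$ be the exponential growth rate of the number of self-avoiding polygons through $o$.

It has been conjectured that on every nonamenable transitive graph

1. $\mu_p<\mu$;
2. the SAW is ballistic;
3. $c_n\le C\mu^n$.

See Hutchcroft [Hu, §1] for 2 and 3, and Panagiotis [Pa] and Grimmett [Gr] for 1.

### Previous results

- Nachmias and Peres [NP] proved 2 and 3 under a perturbative condition, which holds when the girth is large in terms of $\|P\|$.
- Hutchcroft [Hu] proved all three when $\operatorname{Aut}(G)$ has a transitive nonunimodular subgroup.
- Extending Madras and Wu [MW], Panagiotis [Pa] proved 1 and 2 for all regular tessellations of the hyperbolic plane, and 3 for all but two of them. He also showed that 1 implies 2.
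- Lehner, Lindorfer and Panagiotis [LLP] proved all three for graphs with infinitely many ends. When no end is fixed by $\operatorname{Aut}(G)$, they also obtained the asymptotics of $c_n$ along residue classes.
- Grimmett and Li [GL] proved locality of $\mu$ for graphs with suitable height functions.

### New results

We prove the conjectures in full.

**Theorem 1.** *For every $d$ and $\rho<1$ there is $M=M(d,\rho)<\infty$ such that, for every transitive graph of degree $d$ with $\|P\|\le\rho$, the matrix*
$$\mathcal G(x,y)=\sum_{n\ge0}c_n(x,y)\mu^{-n}$$
*has norm at most $M$ on $\ell^2(V)$.*

On an amenable graph $\mathcal G$ is unbounded, as one sees by testing on Følner sets. So boundedness of $\mathcal G$ characterises nonamenability.

**Corollary 2.** *There are $C,c>0$, depending only on $d$ and $\rho$, such that the following hold for all such graphs and all $n\ge1$.*

- *(a) $c_n(x,y)\le Ce^{-cn}\mu^n$ for all $x,y$. In particular $\mu_p\le e^{-c}\mu$. Moreover $\sum_x\mathcal G(o,x)^2\le C$.*
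- *(b) $\mathbb P_n\big(\operatorname{dist}(o,\omega(n))\le cn\big)\le Ce^{-cn}$.*
- *(c) $\mu^n\le c_n\le C\mu^n$.*
- *(d) If two such graphs $G,G'$ have isomorphic rooted balls of radius $n$, then $|\log\mu(G)-\log\mu(G')|\le C/n$.*

**Theorem 3.** *For every nonamenable transitive graph there are $A\ge1$ and $\varepsilon>0$ such that*
$$c_n=A\mu^n\big(1+O(e^{-\varepsilon n})\big).$$
*Moreover, $\mathbb P_n$ converges weakly to a probability measure on infinite SAWs.*

These results apply to every Cayley graph of every finitely generated nonamenable group.

### The idea

Long SAWs can be kept apart by joining them with *connectors*: families of short SAWs whose endpoint kernel has small norm relative to its total critical weight. Simple random walk supplies connectors, but at a cost. A norm ratio of $e^{-h}$ comes with weight only $e^{-\alpha h}$, where $\alpha$ may be large.

Suppose $\mathcal G$ is unbounded. Then there are many long SAWs that, in a suitable sense, contain no connector. We alternate such walks with connectors. The junctions can almost be recovered from the resulting walk, so the freedom to choose the lengths of the long pieces is a real gain in weight. The result is a connector on a larger scale, with $\alpha$ reduced by a fixed amount. After boundedly many rounds $\alpha$ is negative, contradicting the definition of $\mu$.

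The percolation analogue of Theorem 1, conjectured by Hutchcroft, was recently proved in [OA]. That proof also compares norms of endpoint kernels with their total mass, and also uses loop-erased random walks for surgery. It relies on the product structure of percolation, and we use no result from it.

## 2. Notation

Fix $d$ and $\rho$ with $\|P\|\le\rho<1$, and put $z=1/\mu\in[1/d,1]$. In Sections 2–7, all constants depend only on $d$ and $\rho$. The constants $C,c$ may change from line to line.

For a set $\mathcal A$ of finite walks, put
$$K_{\mathcal A}(x,y)=\sum_{\omega\in\mathcal A,\ \omega:x\to y}z^{|\omega|},\qquad \|\mathcal A\|=\|K_{\mathcal A}\|_{\ell^2\to\ell^2}\in[0,\infty].$$
Write $\mathcal{AB}$ for the set of concatenations and $\mathcal A^*$ for the set of reversals. The norm is monotone and subadditive, and satisfies $\|\mathcal{AB}\|\le\|\mathcal A\|\|\mathcal B\|$ and $\|\mathcal A^*\|=\|\mathcal A\|$.

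"Invariant" means invariant under $\operatorname{Aut}(G)$. For invariant $\mathcal A$, define the *mass* and the *norm ratio*
$$m(\mathcal A)=\sum_yK_{\mathcal A}(o,y),\qquad \sigma(\mathcal A)=\|\mathcal A\|/m(\mathcal A).$$
Let $\mathcal W$ be the set of all SAWs, and let $\mathcal W_n$ and $\mathcal W_{\le n}$ consist of those of length $n$ and at most $n$. Thus $\mathcal G=K_{\mathcal W}$ and $\|\mathcal W_{\le n}\|\le d^{n+1}$. When convenient we identify a walk with its vertex set.

The modular function is $\Delta(x,y)=|\operatorname{Stab}_y x|/|\operatorname{Stab}_x y|$. It satisfies $\Delta(x,y)\Delta(y,w)=\Delta(x,w)$ and the mass-transport principle
$$\sum_yF(x,y)=\sum_yF(y,x)\Delta(x,y)$$
for every invariant $F\ge0$; see [LP, Chapter 8]. The graph is *unimodular* if $\Delta\equiv1$. In that case an invariant nonnegative kernel has equal row and column sums, and these bound its norm. In particular $\|\mathcal A\|\le m(\mathcal A)=m(\mathcal A^*)$.

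## 3. Cutting walks

Put $\kappa=(1-\rho)/2$. For finite $\Lambda\subset V$ and $a\in\Lambda$, let $e_\Lambda(a)$ be the probability that simple random walk from $a$ never returns to $\Lambda$. Set $e_\Lambda=0$ off $\Lambda$. Call $a$ *exposed in* $\Lambda$ if $e_\Lambda(a)\ge\kappa$. It is then exposed in every subset of $\Lambda$ containing it.

**Lemma 3.1.** *At least $\kappa|\Lambda|$ vertices are exposed in $\Lambda$.*

*Proof.* By the last-exit decomposition, the probability of hitting $\Lambda$ is $u=\sum_{t\ge0}P^te_\Lambda\in\ell^2(V)$. Hence
$$\sum_ae_\Lambda(a)=\langle u,(I-P)u\rangle\ge(1-\rho)\|u\|_2^2\ge2\kappa|\Lambda|.$$
The unexposed vertices contribute at most $\kappa|\Lambda|$ to this sum. ∎

For a SAW $\omega$, start independent simple random walks at its two ends. Let $\operatorname{esc}(\omega)$ be the probability that their ranges after time $0$ are disjoint from $\omega$ and from each other. Put $\operatorname{esc}(\omega)=0$ if $\omega$ is not self-avoiding.

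Fix an integer $r\ge1$ with $\sum_{j\ge r}(j+1)\rho^j\le\kappa^2/2$. Put $b=d^r$, which bounds the number of vertices at distance less than $r$ from a given vertex. Fix an integer $L_0\ge64b/\kappa^2$. For integers $L\ge L_0$ define
$$\mathcal E_L=\{\omega\in\mathcal W_{\le L}:\operatorname{esc}(\omega)\ge1/L\},$$
$$\mathcal Y_L=\{\omega\in\mathcal W_{\le L}:\text{the ends of }\omega\text{ are exposed in }\omega\text{ and at distance}\ge r\}.$$

Independent random walks from vertices $x,y$ at distance at least $r$ meet with probability at most $\sum_{s,t}P^{s+t}(x,y)\le\kappa^2/2$. Therefore
$$\operatorname{esc}\ge\kappa^2/2\ge1/L_0\ \text{ on }\mathcal Y_L,\qquad\text{so }\mathcal Y_L\subset\mathcal E_L.\tag{3.1}$$
These sets are nonempty. Indeed, a SAW of length $L_0$ has more than $b$ exposed vertices, so two of them are at distance at least $r$.

A *goodness rule* is an invariant rule that declares some of the exposed vertices of each finite set $\Lambda$ to be *good in* $\Lambda$, in such a way that:

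- at least $\kappa|\Lambda|/2$ vertices are good in $\Lambda$;
- a vertex good in $\Lambda$ is good in every subset of $\Lambda$ containing it.

**Lemma 3.2.** *Let $N\ge L_0$ and suppose $\|\mathcal W\|>2d^{2N+2}$. For any goodness rule, the set $\mathcal X$ of walks $\omega\in\mathcal Y_N$ with both ends good in $\omega$ satisfies $\|\mathcal X\|\ge\kappa\sqrt N/8$.*

*Proof.* Let $\mathcal Z$ be the set of SAWs with length in $[\kappa N/8,N]$ and both ends good.

A SAW of length $n>N$ has more than $\kappa n/4+2$ good vertices. So one of them cuts it into two parts of length at least $\kappa n/8$. Cut there, and repeat on each part until all parts have length at most $N$. Each cut vertex remains good in the parts adjacent to it. Thus
$$\mathcal W\subset\bigcup_{j\ge0}\mathcal W_{\le N}\mathcal Z^j\mathcal W_{\le N},$$
and the hypothesis forces $\|\mathcal Z\|>1/2$.

Each walk in $\mathcal Z$ has at least $\kappa^2N/16-2b\ge\kappa^2N/32$ good vertices at distance at least $r$ from both ends. Cutting at any one of them gives two walks in $\mathcal X$. Hence $(\kappa^2N/32)K_{\mathcal Z}\le K_{\mathcal X}^2$ entrywise. Taking norms finishes the proof. ∎

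## 4. Gluing walks

In Sections 4 and 5, $G$ is unimodular.

Let $\mathcal A_1,\dots,\mathcal A_k$ be nonempty invariant sets of SAWs of bounded length, and let $\ell\ge1$. Form a random chain $B_1\cdots B_k$ of *blocks* $B_i=S_i^-\omega_iS_i^+$. Each piece starts where the previous one ends and is otherwise independent of the earlier pieces.

- The *core* $\omega_i$ is chosen from $\mathcal A_i$ with probability $z^{|\omega_i|}/m(\mathcal A_i)$.
- The pieces $S_i^\pm$ are simple random walks of $\ell$ steps, except that $S_1^-$ and $S_k^+$ have $t\ge\ell$ steps. All our estimates are uniform in $t$.

By mass transport, the probability of an invariant event can be computed with any chosen junction placed at $o$. The pieces before that junction are then sampled backwards. A reversed random walk is a random walk, and a reversed core is sampled from $\mathcal A_i^*$. By transitivity, invariant events determined by disjoint runs of consecutive blocks are independent.

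Let $\pi_i$ be the loop erasure of $S_i^+S_{i+1}^-$, and put
$$\Omega=\omega_1\pi_1\omega_2\cdots\pi_{k-1}\omega_k.$$
We regard $\Omega$ as starting at $o$. Define the following events.

- $E_i$: the core $\omega_i$, the walk $S_i^-$ without its last time, and the walk $S_i^+$ without its first time are pairwise disjoint.
- $I_{i,i+1}$: either $S_i^-\omega_i$ meets $B_{i+1}$, or $B_i$ meets $\omega_{i+1}S_{i+1}^+$.
- $I_{ij}$, for $j\ge i+2$: $B_i$ meets $B_j$.

We bound intersections by first moments. For a run $U$ of consecutive pieces, let $T_U(x,y)$ be its expected number of visits to $y$ when it starts at $x$. Suppose $U$ precedes $U'$, and let $Q$ be the transition kernel of the pieces between them. Placing the end of $U$ at $o$ gives
$$\mathbb P(U\text{ meets }U')\le\sum_yT_{U^*}(o,y)\,(QT_{U'})(o,y)\le\|T_{U^*}\|\,\|Q\|\,\|T_{U'}\|.\tag{4.1}$$
In bounding $\|Q\|$, each random walk piece contributes a factor $\rho^\ell$ and each core a factor $\sigma(\mathcal A_i)\le1$.

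Let $L\ge L_0$. If $U$ lies within one block and contains no core longer than $L$, then
$$\|T_U\|,\ \|T_{U^*}\|\le L+\frac2{1-\rho}\le2L.\tag{4.2}$$
Let $\ell(L)$ be the least integer with $128L^4\rho^{\ell(L)}\le1$. Thus $\ell(L)\le C\log L$.

**Lemma 4.1.** *Let $L\ge L_0$ and $\ell\ge\ell(L)$. Suppose that $\operatorname{esc}\ge1/L$ on every $\mathcal A_i$, and that for all $t$,*
$$\mathbb P(I_{ij})\le16L^2\rho^{\ell(j-i)}\qquad(i<j).\tag{4.3}$$
*Then $\mathbb P\big(\operatorname{esc}(\Omega)\ge(4L)^{-k}\big)\ge(4L)^{-k}$. The hypotheses hold whenever all $\mathcal A_i\subset\mathcal E_L$.*

*Proof.* We use an induction of the kind used for the Lovász local lemma. Let $u_j$ be the probability that $E_1,\dots,E_j$ occur and that no $I_{ii'}$ with $i'\le j$ occurs. Put $u_0=1$. By independence, and since $\mathbb P(E_j)\ge1/L$,
$$u_j\ge\frac{u_{j-1}}L-\sum_{i<j}u_{i-1}\mathbb P(I_{ij}).$$
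We claim that $u_j\ge u_{j-1}/(2L)$. If this holds for smaller indices, then $u_{i-1}\le(2L)^{j-i}u_{j-1}$. Also $\mathbb P(I_{ij})\le(8L^2)^{-(j-i)}$ by (4.3). So the sum is at most $u_{j-1}\sum_{n\ge1}(4L)^{-n}\le u_{j-1}/(2L)$, which proves the claim. Thus $u_k\ge(2L)^{-k}$.

On the event defining $u_k$, the walks
$$S_1^-,\quad\omega_1,\quad S_1^+S_2^-,\quad\omega_2,\quad\dots,\quad\omega_k,\quad S_k^+$$
meet one another only at the junctions between consecutive ones. So $\Omega$ is self-avoiding, and the two outer walks avoid $\Omega$ and each other for $t$ steps. Letting $t\to\infty$ gives $\mathbb E\operatorname{esc}(\Omega)\ge(2L)^{-k}\ge2(4L)^{-k}$. The conclusion follows because $\operatorname{esc}\le1$.

If all $\mathcal A_i\subset\mathcal E_L$, then (4.1) and (4.2) give $\mathbb P(I_{i,i+1})\le8L^2\rho^\ell$, and $\mathbb P(I_{ij})\le4L^2\rho^{2\ell(j-i-1)}$ for $j\ge i+2$. These imply (4.3). ∎

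In the setting of Lemma 4.1, take $\ell=\ell(L)$. Let $\mathcal O$ be the invariant set of possible values $\eta$ of $\Omega$, from any starting vertex, with $\operatorname{esc}(\eta)\ge(4L)^{-k}$. Suppose each $\eta\in\mathcal O$ has at most $D$ *factorisations* $\omega_1\pi_1\cdots\omega_k$ with $\omega_i\in\mathcal A_i$ and $|\pi_i|\le2\ell$. Then
$$\mathbb P(\Omega=\eta)\le D\,d^{2\ell k}z^{|\eta|}\Big/\prod_im(\mathcal A_i).$$
Also $\mathcal O\subset\mathcal A_1\mathcal W_{\le2\ell}\mathcal A_2\cdots\mathcal W_{\le2\ell}\mathcal A_k$. Since $d^{2\ell+1}\le L^C$, Lemma 4.1 gives
$$m(\mathcal O)\ge D^{-1}L^{-Ck}\prod_im(\mathcal A_i),\qquad\|\mathcal O\|\le L^{Ck}\prod_i\|\mathcal A_i\|.\tag{4.4}$$

**Lemma 4.2.** *There is $C_0\ge1$ such that $m(\mathcal E_L)\le L^{C_0}$ for all $L\ge L_0$.*

*Proof.* Take all $\mathcal A_i=\mathcal E_L$. A factorisation is determined by the lengths of its factors, so we may take $D=((L+1)(2\ell+1))^k$. By (4.4) and the definition of $\mu$,
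$$\big(L^{-C}m(\mathcal E_L)\big)^k\le m(\mathcal W_{\le k(L+2\ell)})=e^{o(k)}\qquad(k\to\infty).$$
Take $k$th roots. ∎

## 5. Proof of Theorem 1 for unimodular graphs

An *$(\alpha,q,L)$-connector* is an invariant set $\mathcal C\subset\mathcal E_L$, where $L\ge L_0$, such that
$$\sigma(\mathcal C)\le L^{-q},\qquad m(\mathcal C)\ge L^{-\alpha q}.$$
Put $\alpha_0=3\log d/\log(1/\rho)$ and $\beta=1/(4C_0)$.

**Lemma 5.1.** *There are pairs $(q,L)$ with $q$ arbitrarily large, depending only on $d$ and $\rho$, for which an $(\alpha_0,q,L)$-connector exists.*

*Proof.* Apply Lemma 4.1 with $k=2$, $\mathcal A_1=\mathcal A_2=\mathcal E_{L_0}$ and $\ell$ large. Put $p(\eta)=\mathbb P(\Omega=\eta)$, extended invariantly to all starting vertices. Every positive value of $p$ is at least $cd^{-2\ell}$. The transition kernel of $\Omega$ has norm at most $\rho^{2\ell}$, because loop erasure preserves endpoints.

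Sort the walks $\eta$ with $p(\eta)>0$ and $\operatorname{esc}(\eta)\ge(4L_0)^{-2}$ by their length and by the dyadic interval containing $p(\eta)$. There are at most $C\ell^2$ classes, so one class $\mathcal C$ has probability at least $c\ell^{-2}$. On this class $z^{|\eta|}$ is proportional to $p(\eta)$ up to a factor $2$. For large $\ell$ it follows that
$$\sigma(\mathcal C)\le C\ell^2\rho^{2\ell}\le\rho^\ell,\qquad\mathcal C\subset\mathcal E_{3\ell},\qquad m(\mathcal C)\ge d^{-3\ell}=\rho^{\alpha_0\ell}.$$
Take $L=3\ell$ and define $q$ by $L^{-q}=\rho^\ell$. ∎

The next proposition is the main step.

**Proposition 5.2.** *There are constants $q_0$ and $C_1$ with the following property. Suppose an $(\alpha,q,L)$-connector exists with $\alpha\le\alpha_0$ and $q\ge q_0$. Put $N=\lfloor L^{\beta q}\rfloor$ and suppose $\|\mathcal W\|>2d^{2N+2}$. Then there is a connector with parameters*
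$$\Big(\alpha-\frac\beta4,\ \frac{q-C_1}5,\ L^{5\lceil q\rceil}\Big).$$

*Proof.* Throughout, $q_0$ is sufficiently large; in particular $N\ge L$. Put $\ell=\ell(L)$ and $k=\lceil q\rceil$. Let $\mathcal C$ be the union of the given connector and its reversal. Then
$$\mathcal C=\mathcal C^*\subset\mathcal E_L,\qquad\sigma(\mathcal C)\le2L^{-q},\qquad m(\mathcal C)\ge L^{-\alpha q}.$$

**Step 1: a goodness rule adapted to $\mathcal C$.** Let $T$ be the expected-visits kernel of an $\ell$-step random walk, followed by a core from $\mathcal C$, followed by an infinite random walk. As in (4.2), $\|T\|\le2L$. Call $a$ good in $\Lambda$ if it is exposed in $\Lambda$ and
$$(P^\ell T\mathbf 1_\Lambda)(a)\le8L^2\rho^\ell.\tag{5.1}$$
Since $\langle\mathbf 1_\Lambda,P^\ell T\mathbf 1_\Lambda\rangle\le2L\rho^\ell|\Lambda|$, at most $|\Lambda|/(4L)\le\kappa|\Lambda|/2$ vertices of $\Lambda$ violate (5.1). Condition (5.1) passes to subsets. So by Lemma 3.1 this is a goodness rule. Let $\mathcal X$ be the set given by Lemma 3.2.

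**Step 2: removing walks that contain a connector.** Put $\mathcal D=\mathcal W_{\le2\ell}\,\mathcal C\,\mathcal W_{\le2\ell}$. By Lemma 4.2, $\|\mathcal D\|\le L^{C-q}$ and $\|\mathcal Y_N\|\le N^{C_0}\le L^{q/4}$. Hence $\|\mathcal Y_N\mathcal D\mathcal Y_N\|\le L^{C-q/2}\le1$. Mass dominates norm, so
$$m(\mathcal X\setminus\mathcal Y_N\mathcal D\mathcal Y_N)\ge\kappa\sqrt N/8-1.$$
Sorting lengths dyadically, we find an integer $n$ and an invariant set
$$\mathcal X'\subset\mathcal X\setminus\mathcal Y_N\mathcal D\mathcal Y_N$$
whose walks have lengths in $[n,2n)$, and such that $m(\mathcal X')\ge L^{\beta q/3}$.

**Step 3: gluing.** Form the chain with the $2k+1$ sets
$$\mathcal C,\ \mathcal X',\ \mathcal C,\ \dots,\ \mathcal X',\ \mathcal C.$$
We check the hypotheses of Lemma 4.1 with the parameter $L$, even though walks in $\mathcal X'$ may be much longer than $L$. The escape condition follows from (3.1). For (4.3) there are three cases.

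- Suppose $j\ge i+2$ and both cores come from $\mathcal C$. Then (4.1) gives $\mathbb P(I_{ij})\le4L^2\rho^{2\ell(j-i-1)}$.

- Suppose $j\ge i+2$ and at least one of the two cores comes from $\mathcal X'$. Then a core from $\mathcal C$ lies strictly between them. Since $N\le L^{q/4}$,
$$\mathbb P(I_{ij})\le(2N)^2\cdot2L^{-q}\rho^{2\ell(j-i-1)}\le\rho^{\ell(j-i)}.$$

- Suppose $j=i+1$. By reversal we may assume $\omega_i\in\mathcal X'$. On $I_{i,i+1}$, either $\omega_i$ meets $B_{i+1}$, or $S_i^-$ meets $B_{i+1}$, or $S_i^+$ meets $\omega_{i+1}S_{i+1}^+$. The first event has probability at most $8L^2\rho^\ell$, by (5.1) at the end of $\omega_i$. Each of the other two has probability at most $4L^2\rho^\ell$, by (4.1) and (4.2).

Thus (4.4) applies to the resulting set $\mathcal O$.

**Step 4: there are few factorisations.** We claim that one can take $D=L^{Ck}$, with $C$ independent of $q$. Fix $\eta\in\mathcal O$ and choose the lengths of its factors from left to right. A factor from $\mathcal C$ has at most $L+1$ possible lengths, and a factor $\pi_i$ has at most $2\ell+1$.

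Call the factors from $\mathcal X'$ $x_1,\dots,x_k$. The factor $x_k$ ends within $L+2\ell$ steps of the end of $\eta$, which leaves at most $L+2\ell+1$ choices.

Now let $i<k$ and fix the starting time of $x_i$. Among the factorisations with this starting time, take one in which $x_i$ is shortest. It continues as $x_i\,g\,x_{i+1}$ with $g\in\mathcal D$. Any other choice $x_i'$ either ends within $g$, or has the form
$$x_i'=x_i\,g\,y.$$
In the second case $|y|<n\le|x_{i+1}|$. So $y$ is both an initial segment of $x_{i+1}$ and a final segment of $x_i'$. It follows that both ends of $y$ are exposed in $y$. Since $x_i\in\mathcal Y_N$ and $x_i'\notin\mathcal Y_N\mathcal D\mathcal Y_N$, the ends of $y$ must be at distance less than $r$. As $\eta$ is self-avoiding, this leaves at most $b$ choices for $y$.

So $x_i$ has at most $L+4\ell+1+b$ possible lengths. This proves the claim.

**Step 5: the new parameters.** By (4.4), Step 4 and $\sigma(\mathcal X')\le1$, there is a constant $C_1$ such that
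$$\sigma(\mathcal O)\le L^{-k(q-C_1)},\qquad m(\mathcal O)\ge L^{-C_1k-\alpha q(k+1)+\beta qk/3}.$$
Enlarge $q_0$ so that $\beta q_0/12\ge C_1+\alpha_0+\alpha_0C_1$. Using $\alpha q\le\alpha_0k$, we get
$$m(\mathcal O)\ge L^{-(\alpha-\beta/4)k(q-C_1)}.$$
Walks in $\mathcal O$ have length at most $(k+1)(L+4\ell+N)\le L^{5k}$, and they satisfy $\operatorname{esc}\ge(4L)^{-(2k+1)}\ge L^{-5k}$. So $\mathcal O\subset\mathcal E_{L^{5k}}$ is the required connector. ∎

**Conclusion.** Put $J=\lceil4(\alpha_0+1)/\beta\rceil$. Take a connector from Lemma 5.1 with $q$ so large that the first $J$ iterates of $q\mapsto(q-C_1)/5$ all exceed $\max(q_0,C_0)$. The values of $N$ in $J$ successive applications of Proposition 5.2 depend only on $d$ and $\rho$. Let $N_*$ be the largest of them.

If $\|\mathcal W\|>2d^{2N_*+2}$, then all $J$ applications are valid. They produce an $(\alpha,q,L)$-connector with $\alpha\le-1$ and $q>C_0$. Its mass is at least $L^q>L^{C_0}$, contradicting Lemma 4.2. Therefore $\|\mathcal W\|\le2d^{2N_*+2}$. ∎

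## 6. Proof of Theorem 1 for nonunimodular graphs

This case is essentially due to Hutchcroft [Hu]. We include a short proof to obtain uniform constants. It uses the bridge decompositions of Hammersley–Welsh and Kesten (see [MS]).

Call $H(x)=\log\Delta(o,x)$ the *height* of $x$. A nonzero height increment along an edge has absolute value between $t_1=\log\frac d{d-1}$ and $\log d$. Let $t_0$ be the largest increment. Every vertex has incident edges with increments $t_0$ and $-t_0$. Put
$$\tilde m(\mathcal A)=\sup_x\sum_yK_{\mathcal A}(x,y)\Delta(x,y)^{1/2}.$$
This is submultiplicative. By mass transport, $\tilde m(\mathcal A^*)=\tilde m(\mathcal A)$ for invariant $\mathcal A$. The Schur test with the function $e^{H/2}$ gives $\|\mathcal W\|\le\tilde m(\mathcal W)$. So it suffices to prove
$$\tilde m(\mathcal W)\le C.\tag{6.1}$$

A *bridge* is a SAW $\omega$ of length $n\ge1$ with $H(\omega(0))>H(\omega(i))\ge H(\omega(n))$ for $1\le i\le n$. Its *span* $H(\omega(0))-H(\omega(n))$ is at least $t_1$. Bridges concatenate to bridges and factor uniquely into irreducible ones. The irreducible bridges have mass at most $1$, since otherwise $\sum c_ns^n$ would diverge for some $s<z$.

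Hence the mass of bridges with span in a given interval is the expected number of visits to that interval by a possibly killed renewal process with steps at least $t_1$. For an interval of length $2t_0$, this is at most $C$.

Call $\lfloor H(x)/t_0\rfloor$ the *level* of $x$. Let $\mathcal B_j$ be the set of SAWs whose ends have levels differing by $j$ and which stay weakly between those levels. Adding an edge of increment $\pm t_0$ at each end turns such a walk into a bridge or a reversed bridge, with span in $[(j+1)t_0,(j+3)t_0]$. Therefore $\tilde m(\mathcal B_j)\le Ce^{-jt_0/2}$.

Split any SAW at a visit to its lowest level, and read both halves from that vertex. Cut each half at its last visit to its highest level, cut the remainder at its last visit to its lowest level, and so on. The successive pieces lie in sets $\mathcal B_{j_1},\mathcal B_{j_2},\dots$ with $j_1\ge j_2>j_3>\cdots$. Thus
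$$\tilde m(\mathcal W)\le\prod_{j\ge0}\big(1+\tilde m(\mathcal B_j)\big)^4\le C.$$
This proves (6.1) and completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

Write $K_n=K_{\mathcal W_n}$ and $a_n=z^nc_n\ge1$.

Cutting a SAW at each of its vertices gives $(n+1)K_n\le\mathcal G^2$ entrywise. So $\|K_n\|\le1/2$ for $n=\lceil2M^2\rceil$. The norms $\|K_n\|$ are submultiplicative and at most $M$, so
$$\|K_n\|\le Ce^{-cn}.\tag{7.1}$$
This and Theorem 1 give (a). For (b), sum the bound $\mathbb P_n(\omega(n)=x)\le K_n(o,x)\le Ce^{-cn}$ over a ball of radius $c'n$, with $c'$ small.

For (c) we use the standard bubble inequality [MS, §1.5] and a submultiplicativity argument as in [Hu]. Let $\chi(s)=\sum c_ns^n$ for $0<s<z$. Given a SAW $\omega$ from $o$ to $x$ and a SAW $\omega'$ from $x$, let $w$ be the first vertex of $\omega$ that lies on $\omega'$. Following $\omega$ to $w$ and then $\omega'$ from $w$ gives a SAW with a marked vertex. What remains is two SAWs between $w$ and $x$. Hence
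$$\chi(s)^2\le M^2\,(s\chi(s))'.$$
Dividing by $(s\chi)^2$ and integrating from $s$ to $z$ gives $\chi(s)\le M^2/(1-s/z)$. Taking $s=zn/(n+1)$ yields $\sum_{j\le n}a_j\le eM^2(n+1)$. Finally,
$$\sqrt{a_n}\le\sqrt{a_ja_{n-j}}\le\tfrac12(a_j+a_{n-j})\qquad(0\le j\le n).$$
Averaging over $j$ gives $a_n\le e^2M^4$, which is (c).

By (c), $0\le\frac1n\log c_n-\log\mu\le C/n$. The ball of radius $n$ determines $c_n$, so (d) follows. ∎

## 8. Proof of Theorem 3

Constants may now depend on $G$. For a finite walk $\eta$, let $c_n[\eta]$ be the number of $n$-step SAWs beginning with $\eta$, and put $\chi_\eta(s)=\sum_nc_n[\eta]s^n$. We first continue these functions meromorphically past the circle $|s|=z$. We then show that $z$ is the only pole on that circle.

### 8.1 Meromorphic continuation

We apply the lace expansion of Brydges and Spencer [BS] to long loops only.

By (7.1) there is $s_1>z$ with $B:=\sum_n(s_1/z)^n\|K_n\|<\infty$. For a large integer $R$, let $\delta$ be the part of this sum with $n\ge R/3$. Thus $\delta\to0$ as $R\to\infty$.

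Call a walk *locally self-avoiding* if $\omega(i)\ne\omega(j)$ whenever $0<j-i\le R$. Put $U_{ij}=-1$ if $j-i>R$ and $\omega(i)=\omega(j)$, and $U_{ij}=0$ otherwise. Set $\Pi(\omega)=1$ if $|\omega|=1$. If $|\omega|=n\ge2$, set
$$\Pi(\omega)=\sum_\Gamma\prod_{ij\in\Gamma}U_{ij},$$
where $\Gamma$ ranges over the sets of pairs whose open intervals $(i,j)$ have union $(0,n)$. Expanding the product and cutting at the uncovered times gives
$$\prod_{i<j}(1+U_{ij})=\sum_{\omega=\omega_1\cdots\omega_p}\Pi(\omega_1)\cdots\Pi(\omega_p).\tag{8.1}$$

We claim that, for large $R$,
$$\sum_\omega s_1^{|\omega|}|\Pi(\omega)|<\infty,\tag{8.2}$$
where the sum is over locally self-avoiding walks of positive length from $o$.

The lace resummation [MS, §5.2] is an algebraic identity valid for arbitrary $U_{ij}$. For $|\omega|\ge2$ it states that
$$\Pi(\omega)=\sum_{\text{laces }\mathcal L}\ \prod_{ij\in\mathcal L}U_{ij}\prod_{ij\text{ compatible with }\mathcal L}(1+U_{ij}).$$
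We use the following standard facts. For the one-edge lace, every other pair is compatible. A lace with $p\ge2$ edges divides the time interval into $2p-1$ subintervals, and every pair within one subinterval is compatible with it. Each lace edge covers at most three subintervals, and each subinterval is covered by at most two edges.

The one-edge laces therefore contribute only polygons, whose total weight at $s_1$ is finite.

For $p\ge2$, a contributing walk consists of $2p-1$ SAWs joining the successive terms of a sequence
$$o=x_1,\ x_2,\ x_1,\ x_3,\ x_2,\ \dots,\ x_p,\ x_{p-1},\ x_p.$$
Each lace edge has length greater than $R$, so at least $p/2$ of these SAWs have length at least $R/3$. Fix which ones they are. Bound the kernel of the last SAW pointwise by its norm. Then sum over $x_p,x_{p-1},\dots,x_2$ in turn. Each variable occurs in exactly two remaining kernels, so Cauchy–Schwarz bounds its sum by the product of their norms. The total is at most $(2B)^{2p-1}\delta^{p/2}$. This is summable in $p$ for small $\delta$, proving (8.2).

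Define the *state* of a locally self-avoiding walk to be the $\operatorname{Aut}(G)$-orbit of its last $R$ steps, or of the whole walk if it is shorter. There are finitely many states. Let $Q_s(u,v)$ be the sum of $s^{|\omega|}\Pi(\omega)$ over the walks $\omega$ that extend a representative of $u$ to a locally self-avoiding walk with state $v$. By (8.2), the matrix $Q_s$ is analytic in $|s|<s_1$, and $Q_0=0$.

In (8.1), group together the factors up to the first cut at or after time $|\eta|$. This gives, near $s=0$,
$$\chi_\eta(s)=v_\eta(s)(I-Q_s)^{-1}\mathbf 1.$$
The row vector $v_\eta$ is analytic in $|s|<s_1$ by (8.2), since all but the last of the grouped factors lie inside $\eta$. So $\chi_\eta$ is meromorphic in this disc, with poles among the zeros of $\det(I-Q_s)$.

By Corollary 2(c), there are no poles in $|s|<z$, and those on $|s|=z$ are simple. Hence there are $\varepsilon>0$ and a finite subset $Z\ni1$ of the unit circle such that
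$$z^nc_n[\eta]=\sum_{\zeta\in Z}\lambda^\zeta[\eta]\,\zeta^{-n}+O_\eta(e^{-\varepsilon n}).\tag{8.3}$$

### 8.2 Measures on rays

A *ray* is a one-sided infinite SAW. The number $\lambda^\zeta[\eta]$ is the Cesàro limit of $(\zeta z)^nc_n[\eta]$. These numbers are consistent as $\eta$ is extended, and $|\lambda^\zeta[\eta]|\le\lambda^1[\eta]$. So they define invariant complex measures $\lambda^\zeta$ on rays, dominated by the positive measure $\lambda=\lambda^1$. The rays from a given vertex have $\lambda$-measure $A\in[1,\infty)$.

**It remains to prove that $\lambda^\zeta=0$ for $\zeta\ne1$.** Then (8.3) gives the asymptotics of $c_n$, and it shows that $\mathbb P_n$ converges to $\lambda/A$ on the rays from $o$.

By (7.1) and Corollary 2(c), the number of $n$-step SAWs from a given vertex that visit a fixed finite set $\Lambda$ after time $t$ is at most $C|\Lambda|e^{-ct}\mu^n$. Summing over the $t$-step SAWs $\xi$ from the end of $\eta$, we deduce
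$$\sum_\xi\Big|\lambda^\zeta[\eta\xi]-(\zeta z)^{|\eta|}\mathbf 1\{\eta\xi\text{ is self-avoiding}\}\lambda^\zeta[\xi]\Big|\le C_\eta e^{-ct}.$$
Letting $t\to\infty$ gives
$$\lambda^\zeta(\eta\,d\xi)=(\zeta z)^{|\eta|}\mathbf 1\{\eta\xi\text{ is a ray}\}\,\lambda^\zeta(d\xi).\tag{8.4}$$
In particular,
$$\lambda\big(\xi(0)=x,\ \xi(t)=y\big)\le AK_t(x,y).\tag{8.5}$$

Suppose $\lambda^\zeta\ne0$. Let $f=d\lambda^\zeta/d\lambda$, defined as the limit of the bounded martingale $f_n=\lambda^\zeta[\xi[0,n]]/\lambda[\xi[0,n]]$. Then $f$ is invariant, $|f|\le1$, and $f\ne0$ on a set of positive measure. By (8.4),
$$f(\eta\xi)=\zeta^{|\eta|}f(\xi)\quad\text{for almost every }\xi\text{ such that }\eta\xi\text{ is a ray}.\tag{8.6}$$
Equation (8.4) also shows that adding or deleting an initial segment preserves null sets. So an almost sure statement about independent rays holds simultaneously for all rays obtained from them by changing initial segments.

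Put
$$\delta_n=\sum_{\eta\in\mathcal W_n,\ \eta(0)=o}z^n\iint\mathbf 1\{\eta\xi,\ \eta\xi'\text{ are rays}\}\,|f(\xi)-f(\xi')|\,\lambda(d\xi)\lambda(d\xi').$$
Compare both $\zeta^nf(\xi)$ and $\zeta^nf(\xi')$ with the value of $f_n$ on $\eta$. By (8.4) and (8.6),
$$\delta_n\le2A\int_{\xi(0)=o}|f-f_n|\,d\lambda\longrightarrow0.\tag{8.7}$$
We now deduce that $\zeta=1$.

### 8.3 The nonunimodular case

Call a ray *descending* if all its later vertices are strictly lower than its first. Let $\mathcal M$ be the set of SAWs whose last vertex has minimal height. A walk in $\mathcal M$ followed by a descending ray is a ray.

Cutting a SAW at a lowest vertex gives
$$n+1\le m(\mathcal W_{\le n})\le m(\mathcal M\cap\mathcal W_{\le n})\,\tilde m(\mathcal W).$$
By (6.1), $m(\mathcal M\cap\mathcal W_n)$ does not tend to $0$. So (8.7) shows that $f$ is almost everywhere constant on descending rays.

By (8.5) and (6.1), almost every ray spends only finitely many steps above any given height. It therefore ends in a descending ray. By (8.4) and (8.6), descending rays have positive measure and the constant is nonzero. Prefixing a downward edge keeps a ray descending and multiplies $f$ by $\zeta$. Hence $\zeta=1$.

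### 8.4 The unimodular case

By mass transport we may reverse $\eta$ in the definition of $\delta_n$. Then $\eta,\xi,\xi'$ all start at $o$, and the condition is that $\eta$ meets $\xi\cup\xi'$ only at $o$. By (7.1), (8.5) and Corollary 2(c), imposing this condition only on $\eta[0,t]$ changes the sum by at most $Ce^{-ct}$. Take Cesàro means in $n$, use (8.7), and let $t\to\infty$. We obtain:

> (∗) For $\lambda^{\otimes3}$-almost every triple of rays $\eta,\xi,\xi'$ from a common vertex, if $\eta$ meets $\xi\cup\xi'$ only at that vertex, then $f(\xi)=f(\xi')$.

We apply (∗) to rays that begin with geodesics. Sample independent rays $\xi^1,\xi^2,\xi^3$ from $o$, using $\lambda$ conditioned on $f\ne0$. For large $t$, let $\tilde\xi^i$ follow a shortest path from $o$ to the set $\xi^i[t,\infty)$ and then continue along $\xi^i$. The geodesic part has length at most $t$. By (8.5) and (7.1), its length is at least $2$ with probability tending to $1$ as $t\to\infty$.

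For each vertex $v$ within distance $2$ of $o$, fix an automorphism $g_v$ taking $v$ to $o$. Given $n_1,n_2,n_3\in\{0,1,2\}$, put
$$\theta^i=g_{\tilde\xi^i(n_i)}\,\tilde\xi^i[n_i,\infty).$$
These are rays from $o$, and $f(\theta^i)=\zeta^{-n_i}f(\tilde\xi^i)\ne0$.

By independence, (8.5) and (7.1), the probability that $g_v\xi^i[t,\infty)$ meets $g_{v'}\tilde\xi^j$ for some $v,v'$ and some $i\ne j$ is at most $C(t+1)e^{-ct}$. We may therefore fix a realisation with two properties:

- for every choice of the $n_i$, the rays $\theta^i$ meet one another only in their geodesic parts, and hence only at equal times;
- (∗) and (8.6) hold for all rays obtained from the $\theta^i$ by changing initial segments.

Let $u_1$ and $u_2$ be the last times at which $\theta^3$ meets $\theta^1$ and $\theta^2$ respectively, and suppose $u_1\le u_2$. Consider the following three rays from $\theta^3(u_2)$:

- $\theta^3[u_2,\infty)$;
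- $\theta^2[u_2,\infty)$;
- the ray that goes back along $\theta^3$ to time $u_1$ and then follows $\theta^1$.

The first meets the other two only at its start. So (∗) and (8.6) give
$$f(\theta^2)=\zeta^{2(u_2-u_1)}f(\theta^1).\tag{8.8}$$
By symmetry, this formula also holds when $u_2<u_1$.

If $\zeta=-1$, then (8.8) gives $f(\theta^1)=f(\theta^2)$ for every choice of the $n_i$. This is impossible, since changing $n_1$ from $0$ to $1$ changes the sign of $f(\theta^1)$.

If $\zeta\ne\pm1$, then $1,\zeta^{-1},\zeta^{-2}$ are distinct. So we can choose the $n_i$ to make the three values $f(\theta^i)$ distinct. Relabel so that the last meeting time $u$ of $\theta^1$ and $\theta^2$ is the largest of the three pairwise last meeting times. Replace $\theta^2[0,u]$ by $\theta^1[0,u]$. The result is a ray with the same value of $f$, and the three rays still meet only at equal times. Now $u_1=u_2$, so (8.8) gives $f(\theta^1)=f(\theta^2)$, a contradiction.

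Hence $\zeta=1$. This completes the proof of Theorem 3. ∎
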